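\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Do}{\mathsf{D}}
\newcommand{\GW}{\mathsf{G}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ric}{ric}

\title[A dimension-free Obata theorem]{A sharp dimension-free form of Obata's theorem for metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an $RCD^*(K,N)$ space whose spectral gap is almost minimal is close to a spherical suspension. The observable $L^1$-distance between the two spaces is at most a universal constant times the square root of the deficit. The exponent $1/2$ is optimal for every $N>2$. A corollary is a quantitative Gaussian splitting theorem for compact weighted manifolds.
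\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article gives a quantitative form of Obata's theorem for metric measure spaces in which neither the exponent nor the constant depends on the dimension. Reference measures are probability measures with full support, and $\lambda_1$ is the first non-zero eigenvalue of the Laplacian. The main result is the following.

\begin{theorem}\label{main}
There is a universal constant $C$ with the following property. Let $(X,d,m)$ satisfy $RCD^*(K,N)$ with $K>0$ and $N\in(1,\infty)$, and assume that $X$ is not a point. Then there is a closed subset $Y\subset X$, equipped with the restricted distance and a probability measure, such that
\[
\Do(X,\Sigma_{K,N}Y)^2\le C\Big(\frac{N-1}{KN}-\frac1{\lambda_1}\Big).
\]
\end{theorem}

Here $\Sigma_{K,N}Y$ is the spherical suspension over $Y$, and $\Do$ is the $L^1$-version of Gromov's observable distance \cite{Gr}. That is, $\Do(X,X')$ is the infimum of all $r$ for which there is a coupling $\Pi$ of the reference measures such that every $1$-Lipschitz function on either space lies within $r$, in $L^1(\Pi)$, of a $1$-Lipschitz function on the other.

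The right-hand side is non-negative by the Lichnerowicz inequality $\lambda_1\ge KN/(N-1)$. If it vanishes, then $X$ is isomorphic to a suspension, and $\diam X=\pi\sqrt{(N-1)/K}$. This is the theorem of Ketterer \cite{KeO} for $N>1$, which extends the classical theorem of Obata \cite{Ob}. In every dimension, the latitude function of a suspension has mean absolute value comparable to $((N-1)/KN)^{1/2}$. So the error in Theorem \ref{main} is small on the scale on which Lipschitz functions actually fluctuate.

If the constant may depend on $N$, the same rate holds for the distance function itself. Let
\[
\GW(X,X')=\inf_\Pi\iint|d_X(x,y)-d_{X'}(x',y')|\,d\Pi(x,x')\,d\Pi(y,y')
\]
be the $L^1$-Gromov--Wasserstein distance \cite{Me}, up to normalization.

\begin{theorem}\label{distortion}
The space $Y$ in Theorem \ref{main} also satisfies
\[
\GW(X,\Sigma_{K,N}Y)^2\le C(N)\Big(\frac{N-1}{KN}-\frac1{\lambda_1}\Big).
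\]
\end{theorem}

The exponent cannot be improved in either theorem, even for fixed $N$.

\begin{theorem}\label{sharp}
For every $N>2$ there are $c>0$ and $RCD^*(N-1,N)$ spaces $X_r$, $0<r<c$, with $\lambda_1(X_r)\le N+r^2/c$, such that every suspension $W=\Sigma_{N-1,N}Y$ satisfies $\Do(X_r,W)\ge cr$ and $\GW(X_r,W)\ge cr$.
\end{theorem}

Since the constant in Theorem \ref{main} is universal, we can let $N\to\infty$.

\begin{corollary}\label{gauss}
Let $(M,g,e^{-V}\mathrm{vol})$ be a compact connected smooth weighted Riemannian manifold, with convex or empty boundary, such that $\ric+\Hess V\ge K>0$. Then there is a metric measure space $Y$ such that
\[
\Do(M,\R\times Y)^2\le C\Big(\frac1K-\frac1{\lambda_1}\Big),
\]
where $\R$ carries the Gaussian measure of variance $1/K$ and $C$ is universal.
\end{corollary}

Let us compare this with earlier work. For fixed $N$, closeness to a suspension is known in the Gromov--Hausdorff sense. For manifolds it rests on the almost rigidity theory of Cheeger and Colding \cite{CC}, and for $RCD^*$ spaces Cavalletti and Mondino \cite{CM2} obtained it by compactness. The closest quantitative result is due to Cavalletti, Mondino and Semola \cite{CMS}. For essentially non-branching $CD(N-1,N)$ spaces they prove $\pi-\diam X\le C(N)(\lambda_1-N)^{1/N}$, and they compare almost extremal functions with the cosine of a distance function, with an exponent of order $1/N$. Fathi, Gentil and Serres \cite{FGS} and Fathi and Violo \cite{FV} obtain exponents independent of $N$ for the distribution of a single eigenfunction or almost extremal function. Theorem \ref{main} controls all Lipschitz functions at once, and hence the space.

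For $N=\infty$, equality in the spectral gap forces a Gaussian factor, by Cheng and Zhou \cite{CZ} and Gigli, Ketterer, Kuwada and Ohta \cite{GKKO}. Stability of this splitting is known for measures on $\R^n$ \cite{DF,CF}. On curved spaces Bertrand and Fathi \cite{BF} proved stability for the distribution of the eigenfunction and left stability of the splitting open. Corollary \ref{gauss} answers this for compact weighted manifolds. A weak distance is needed here: in Section \ref{final} we show that no dimension-free statement holds for the Gromov--Hausdorff or the Gromov--Prokhorov distance.

The idea of the proof is to place both $X$ and $\Sigma Y$ in the suspension over $X$, and to rotate one into the other along an almost Killing field. As in \cite{CC}, the error is an integral of a Hessian along geodesics. The segment inequality, whose constant is exponential in $N$, is replaced by a dimension-free bound for a transport density. The sharp exponent comes from the fact that a geodesic can leave the rotating hypersurface only if it meets a large Hessian.

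Section 2 collects the tools. In Section 3 we estimate the Hessian of an eigenfunction and construct approximate meridians. Section 4 contains two one-dimensional estimates. In Section 5 we prove Theorems \ref{main} and \ref{distortion} and Corollary \ref{gauss}, and in Section 6 we prove Theorem \ref{sharp}.

\section{Preliminaries}

Theorems \ref{main} and \ref{distortion} are invariant under scaling, so we take $K=N-1$ unless stated otherwise. The letter $C$ denotes universal constants, and $\Lip_1(X)$ is the set of $1$-Lipschitz functions.

\subsection{Riemannian curvature-dimension condition}
Let $X$ satisfy $RCD^*(N-1,N)$ with $N>1$. It is compact and geodesic, $\diam X\le\pi$, and $\lambda_1\ge N$. The last bound implies \cite{GM}
\begin{equation}\label{conc}
\Big\|f-\int f\,dm\Big\|_{L^8}\le CN^{-1/2}\qquad\text{for }f\in\Lip_1(X).
\end{equation}
The local Lipschitz constant of a Lipschitz function $f$ equals $|\nabla f|$ a.e. \cite{Ch}. Almost every pair of points is joined by a unique geodesic \cite{GRS}.

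We use the calculus of \cite{Gi}, with metric tensor $g$. A test function is a Lipschitz function $f\in D(\Delta)$ with $\Delta f\in W^{1,2}$. Eigenfunctions are test functions. Every $v\in D(\Delta)$ belongs to $H^{2,2}$, and for test functions $f$
\begin{equation}\label{hessdef}
\Hess v(\nabla f,\nabla f)=\langle\nabla f,\nabla\langle\nabla v,\nabla f\rangle\rangle-\tfrac12\langle\nabla v,\nabla|\nabla f|^2\rangle .
\end{equation}
The improved Bochner inequality \cite{Ha} gives, for test functions $f$,
\begin{equation}\label{bochner}
\int\Big|\Hess f-\frac{\Delta f}Ng\Big|_{HS}^2dm\le\frac{N-1}N\int(\Delta f)^2dm-(N-1)\int|\nabla f|^2dm .
\end{equation}

\subsection{Spherical suspensions}
Let $I=[-\pi/2,\pi/2]$. For $N\ge1$ let $\nu_N$ be the probability measure on $I$ whose density $h_N$ is proportional to $\cos^{N-1}$. The eigenvalues of $(I,\nu_N)$ are $k(k+N-1)$, and $\sin$ is the eigenfunction for $k=1$. Since $h_N(t)\le C\sqrt Ne^{-(N-1)t^2/2}$, we have
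\begin{equation}\label{moments}
\int(\sqrt N|\sin t|)^p\,d\nu_N(t)\le C(p)\qquad\text{for }p>-1.
\end{equation}

If $\diam Y\le\pi$, then $\Sigma Y=\Sigma_{N-1,N}Y$ is $I\times Y$ with the measure $\nu_N\otimes m_Y$ and the distance
\[
\cos d((a,y),(a',y'))=\sin a\sin a'+\cos a\cos a'\cos d_Y(y,y').
\]
Points at distance zero are identified, and $a$ is called the latitude. The space $\Sigma_{K,N}Y$ is defined by scaling.

\begin{theorem}[\cite{KeC}, see also \cite{GH}]\label{cone}
If $X$ satisfies $RCD^*(N-1,N)$, then $Z=\Sigma_{N,N+1}X$, with the measure $m_Z=\nu_{N+1}\otimes m$, satisfies $RCD^*(N,N+1)$. Moreover
\[
|\nabla f|^2=(\partial_af)^2+\cos^{-2}a\,|\nabla_Xf|^2\qquad m_Z\text{-a.e.},
\]
and $C_c^\infty((-\pi/2,\pi/2))\otimes W^{1,2}(X)$ is dense in $W^{1,2}(Z)$.
\end{theorem}

\subsection{Localization}
We use the needle decomposition of Klartag \cite{Kl}, in the form proved by Cavalletti and Mondino.

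\begin{theorem}[\cite{CM1}]\label{loc}
Let $X$ satisfy $RCD^*(N-1,N)$ and let $F\in\Lip_1(X)$. Let $\mathcal T$ be the union of the non-constant geodesics along which $F$ increases with unit rate. Up to a null set, $\mathcal T$ is a disjoint union of a measurable family of such unit speed geodesics $\gamma_q$, defined on open intervals and called needles, and
\[
m|_{\mathcal T}=\int(\gamma_q)_\#(h_q\,d\tau)\,d\q(q).
\]
The $h_q$ are positive probability densities with $(h_q^{1/(N-1)})''+h_q^{1/(N-1)}\le0$ in the sense of distributions.

If $\rho$ is bounded with mean zero and $F$ maximizes $\int F\rho\,dm$ over $\Lip_1(X)$, then $\rho=0$ a.e. outside $\mathcal T$, and $\int(\rho\circ\gamma_q)h_q\,d\tau=0$ for a.e. $q$.
\end{theorem}

\begin{lemma}\label{second}
Let $f\in D(\Delta)$ be Lipschitz, with $|\Hess f+fg|_{op}\le H$. Along a.e. needle $\gamma$ we have $f\circ\gamma\in W^{2,2}_{loc}$, and a.e.
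\[
(f\circ\gamma)'=\langle\nabla f,\nabla F\rangle\circ\gamma,\qquad|(f\circ\gamma)''+f\circ\gamma|\le H\circ\gamma .
\]
\end{lemma}

\begin{proof}
An $m$-null set meets a.e. needle in a null set. So, a.e. along a.e. needle, $|\nabla F|=1$ and $|1+\alpha(f\circ\gamma)'|\le|\nabla(F+\alpha f)|$ for all rational $\alpha$. Letting $\alpha\to0$ from both sides gives the first formula.

For the second one we use the theorem of Gigli and Tamanini \cite{GT}. If $\boldsymbol\pi$ is a $W_2$-optimal geodesic plan with bounded densities and $f\in H^{2,2}$, then $t\mapsto f\circ\mathrm e_t\in L^2(\boldsymbol\pi)$ is $C^2$. Its second derivative is $\Hess f(\nabla\phi_t,\nabla\phi_t)\circ\mathrm e_t$, where $\mathrm e_t$ is the evaluation map and $\nabla\phi_t$ is the velocity field, whose norm is the speed of the geodesic.

Parametrize the needles by the value of $F$. Fix rationals $\alpha<\beta$ and $l>0$, and an integer $k$. Consider the needles that are defined on $[\alpha,\beta+l]$ and satisfy $h_q\ge1/k$ there. If they have positive measure, take their segments $\gamma_q|_{[\tau,\tau+l]}$, with $\tau$ uniform in $[\alpha,\beta]$. This plan has bounded densities. It is optimal, since testing with $F$ shows $W_2\ge W_1\ge l$ for its marginals. So the claim holds on almost all of these segments, and countably many such plans cover a.e. needle.
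\end{proof}

\subsection{Observable distance}
The triangle inequality for $\Do$ follows by gluing couplings. Gromov's observable distance is defined in the same way with the Ky Fan metric in place of $L^1$, so it is at most $\Do^{1/2}$. Hence $\Do$ vanishes only for isomorphic spaces \cite{Gr,Sh}.

\begin{lemma}\label{dual}
Let $P$ be a probability measure, and let $A_0,A_1\subset L^1(P)$ be convex sets that contain the constants. Their Hausdorff distance is at most
\[
\sup\Big\{\Big|\sup_{f\in A_0}\int\rho f\,dP-\sup_{f\in A_1}\int\rho f\,dP\Big|:\ |\rho|\le1,\ \int\rho\,dP=0\Big\},
\]
provided the inner suprema are finite.
\end{lemma}

\begin{proof}
If $f_0\in A_0$ has distance $r>0$ from $A_1$, the Hahn--Banach theorem gives $|\rho|\le1$ with $\int\rho f_0\,dP\ge r+\sup_{A_1}\int\rho f\,dP$. As $A_1$ contains the constants, $\rho$ has mean zero.
\end{proof}

\section{Hessian estimate and meridians}

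In this section $X$ satisfies $RCD^*(N-1,N)$, and
\[
\Delta u=-\lambda u,\qquad\int u^2dm=\frac1{N+1},\qquad N\le\lambda\le N(1+\delta),\qquad0<\delta\le1 .
\]
We set $H=|\Hess u+ug|_{op}$ and $U=(u^2+|\nabla u|^2)^{1/2}$.

\begin{lemma}\label{hess}
We have $\int H^2dm\le CN\delta$ and $\int(U-1)^2dm\le C\delta$.
\end{lemma}

\begin{proof}
By \eqref{bochner},
\[
\int\Big|\Hess u+\frac\lambda Nug\Big|_{HS}^2dm\le\frac{(N-1)\lambda(\lambda-N)}{N(N+1)}\le2N\delta .
\]
Replacing $\lambda/N$ by $1$ changes the operator norm by at most $\delta|u|$. This proves the first bound.

Since $\nabla U^2=2(\Hess u+ug)\nabla u$, we have $|\nabla U|\le H$. By the spectral gap, the variance of $U$ is at most $C\delta$. Also $\int U^2dm=(1+\lambda)/(N+1)\in[1,1+\delta]$. So the mean $\bar U$ satisfies $|\bar U-1|\le|\bar U^2-1|\le C\delta$.
\end{proof}

As in \cite{CMS}, we now localize $u$. We parametrize all needles by the same model interval.

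\begin{proposition}\label{meridians}
There are a probability space $(Q,\q)$ and a measurable map $T:I\times Q\to X$, independent of $\delta$, such that $T(\cdot,q)$ is $1$-Lipschitz and $T_\#(\nu_N\otimes\q)=m$. Moreover, there are functions $e_0,e_1\ge0$ on $I\times Q$ with
\[
\|e_0\|_{L^2}\le C\sqrt{\delta/N},\qquad\|e_1\|_{L^2}\le C\sqrt\delta,
\]
such that $|u\circ T-\sin t|=e_0$ and, for every Lipschitz function $f$ on $X$,
\begin{equation}\label{velocity}
\big|\cos t\,\partial_t(f\circ T)-\langle\nabla f,\nabla u\rangle\circ T\big|\le\Lip(f)\,e_1\qquad\text{a.e.}
\end{equation}
\end{proposition}

\begin{proof}
Apply Theorem \ref{loc} with $\rho=u$. Let $T(\cdot,q)$ be a monotone map from $(I,\nu_N)$ onto the needle $\gamma_q$ that preserves the measure. Its speed is $h_N(t)/h_q(T(t,q))$. This is at most $1$ by the L\'evy--Gromov inequality for half-lines in the needle \cite{CM1}. We add the points of $X\setminus\mathcal T$ to $Q$, with the measure $m$ and with constant maps $T(\cdot,q)$. Then $w=u\circ T$ has mean zero in $t$ for a.e. $q$.

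Write $w=c(q)\sin t+r$, where $r(\cdot,q)$ is orthogonal to $1$ and $\sin$. Reversing $t$ where necessary, we may assume $c\ge0$. The second non-zero eigenvalue of the model is $2(N+1)$. Hence
\[
\int(w_t^2-Nw^2)=\int(r_t^2-Nr^2)\ge\frac12\int r_t^2\ge N\int r^2 .
\]
We omit the composition with $T$ from the notation. We have $|w_t|\le|\nabla u|$ a.e. and $\int(|\nabla u|^2-Nu^2)\le\delta$. Therefore
\[
\int(|\nabla u|^2-w_t^2)\le\delta,\qquad\int r_t^2\le2\delta,\qquad\int r^2\le\delta/N .
\]
Since $|c-U|\le|r|+|r_t|+(|\nabla u|-|w_t|)$, Lemma \ref{hess} gives $\|c-1\|_{L^2}\le C\sqrt\delta$. So
\[
e_0=|w-\sin t|,\qquad e_1=|w_t-\cos t|+(|\nabla u|^2-w_t^2)^{1/2}
\]
satisfy the stated bounds.

At a.e. point, $|\partial_t((\alpha f+\beta u)\circ T)|\le|\nabla(\alpha f+\beta u)|$ for all $\alpha,\beta$. So there is a vector $V$ in the span of $\nabla f$ and $\nabla u$ with $|V|\le1$, $\partial_t(f\circ T)=\langle\nabla f,V\rangle$ and $w_t=\langle\nabla u,V\rangle$. Then $|\nabla u-w_tV|^2\le|\nabla u|^2-w_t^2$. Thus $|\nabla u-\cos t\,V|\le e_1$, which gives \eqref{velocity}.
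\end{proof}

On the suspension $Z$ of Theorem \ref{cone} we define
\[
s=\sin a,\qquad v=\cos a\;u(x),\qquad\HH=\frac{H(x)}{\cos a},\qquad b=v\nabla s-s\nabla v .
\]
For Lipschitz functions $F$ on $Z$ we have
\begin{equation}\label{field}
\langle\nabla F,b\rangle=u\,\partial_aF-\tan a\,\langle\nabla_XF,\nabla_Xu\rangle .
\end{equation}

\begin{lemma}\label{lift}
The functions $s,v$ are Lipschitz and belong to the domain of the Laplacian of $Z$. They satisfy $\Hess s+sg=0$ and $|\Hess v+vg|_{op}\le\HH$.
\end{lemma}

\begin{proof}
Both gradients are bounded. Integration by parts against the dense class of Theorem \ref{cone} gives $\Delta s=-(N+1)s$ and $\Delta v=-(N+1)v-(\lambda-N)u/\cos a$. These functions are in $L^2(m_Z)$ because $N>1$.

Let $\phi$ be a test function on $X$ and let $\alpha\in\R$. Away from the poles, $f=\alpha a+\phi(x)$ agrees locally with a test function on $Z$, and
\[
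\langle\nabla v,\nabla f\rangle=-\alpha u\sin a+\frac{\langle\nabla_Xu,\nabla_X\phi\rangle}{\cos a},\qquad
|\nabla f|^2=\alpha^2+\frac{|\nabla_X\phi|^2}{\cos^2a}.
\]
Inserting this in \eqref{hessdef} gives
\[
(\Hess v+vg)(\nabla f,\nabla f)=\cos^{-3}a\;(\Hess_Xu+ug_X)(\nabla_X\phi,\nabla_X\phi).
\]
The right-hand side is at most $\HH|\nabla f|^2$ in absolute value. Likewise, $\langle\nabla s,\nabla f\rangle=\alpha\cos a$ gives $(\Hess s+sg)(\nabla f,\nabla f)=0$. These gradients form a vector space that generates the tangent module, by Theorem \ref{cone}.
\end{proof}

\section{Two estimates along geodesics}

In this section $N\ge2$ and $\eps=N^{-1/2}$. On a segment $[0,L]$ with $0<L<\pi$ we use the function
\[
\kappa(\tau)=\frac{\sin\tau+\sin(L-\tau)}{\sin L}=1+\frac{2\sin\frac\tau2\sin\frac{L-\tau}2}{\cos\frac L2}.
\]
Given functions $s,v,\HH$ and an angle $\theta$, we set
\begin{equation}\label{defg}
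\ell_\theta=s\cos\theta-v\sin\theta,\qquad\sigma=\frac{|s|}\eps,\qquad
G_\theta=(1+\sigma)\,\HH\,\min\Big\{1,\Big(\frac{\HH\sqrt\sigma}{N|\ell_\theta|}\Big)^{3/2}\Big\}.
\end{equation}
The minimum is $1$ where $\ell_\theta=0$. The point of the next lemma is that $G_\theta$ decays away from $\{\ell_\theta=0\}$.

\begin{lemma}\label{path}
Let $s,v\in W^{2,1}([0,L])$ satisfy $s''+s=0$, $|s'|\le1$ and $|v''+v|\le\HH$. Put $J=vs'-sv'$, $S=\max|s|$ and $E=|\ell_\theta(0)|+|\ell_\theta(L)|$. Then
\[
|J(L)-J(0)|\le NSLE+C\int_0^L(\eps+L)\,\kappa^{3N/4}\,G_\theta\,d\tau .
\]
\end{lemma}

\begin{proof}
Since $G_\theta$ increases with $\HH$, we may assume $\HH=|v''+v|$. Put $D=\int_0^L\HH$. From $J'=-s(v''+v)$ we get $|J(L)-J(0)|\le SD$. So we may assume $S>0$ and $D>NLE$.

The Dirichlet Green function of $-\partial_\tau^2-1$ on $[0,L]$ satisfies
\[
0\le\frac{\sin(\tau\wedge\tau')\sin(L-\tau\vee\tau')}{\sin L}\le\frac{\tau(L-\tau)}{\sin L}\le\frac{8(\kappa(\tau)-1)}L .
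\]
In the last step we used $\sin x\ge2x/\pi$ for the three half angles. Since $|\ell_\theta''+\ell_\theta|\le\HH$, Bernoulli's inequality gives
\begin{equation}\label{green}
|\ell_\theta|\le\kappa E+\frac{8(\kappa-1)}LD\le17\,\kappa^{N/2}\frac D{NL}.
\end{equation}

Next we claim that $\int_0^L(S/|s|)^{1/2}\le4L$. The function $|s|$ is concave on each of its at most two nodal intervals. If there are two, the longer one contains the mirror image of the shorter one. On the longer one, $|s|$ lies above a tent function of height $S$, and the claim follows.

Consequently, the set $A=\{\HH\ge\frac D{8L}(S/|s|)^{1/2}\}$ satisfies $D\le2\int_A\HH$. On $A$, inequality \eqref{green} yields
\[
\frac S\eps\le C\kappa^N\Big(\frac{\HH\sqrt\sigma}{N|\ell_\theta|}\Big)^2 .
\]
Also $S\le|s|+L\le(\eps+L)(1+\sigma)$ everywhere. We combine the two bounds and use $\min\{1,x\}\le\min\{1,x^{3/4}\}$. This gives $S\HH\le C(\eps+L)\kappa^{3N/4}G_\theta$ on $A$. Now integrate over $A$.
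\end{proof}

The second estimate is a weighted $L^\infty$ bound for a transport density. For unweighted bounds in Euclidean space see \cite{FM}.

\begin{lemma}\label{flux}
Let $h>0$ satisfy $(h^{1/N})''+h^{1/N}\le0$ on an open interval. Let $\Pi$ be a measure on pairs $(x,y)$ whose two marginals are at most $Mh\,d\tau$. Let $L$ and $\kappa$ refer to the segment between $x$ and $y$. Then, for every measurable $G\ge0$,
\[
\int\!\!\int_{[x,y]}(\eps+L)\,\kappa^{3N/4}\,G\,d\tau\,d\Pi(x,y)\le\frac{CM}N\int G\,h\,d\tau .
\]
\end{lemma}

\begin{proof}
Fix $\tau$. For a segment containing $\tau$, let $z$ be an endpoint at which $h$ is smallest. The differential inequality gives $h(\tau)\ge\kappa(\tau)^Nh(z)$. It also gives $(\log h)''\le-N$. Comparing $\log h$ at the two endpoints, we obtain $L\le\frac2N|h'(z)|/h(z)$. Hence
\[
\int1_{\{\tau\in[x,y]\}}(\eps+L)\kappa^{3N/4}d\Pi\le2M\int_{\{h\le h(\tau)\}}\Big(\eps h+\frac2N|h'|\Big)\Big(\frac{h(\tau)}h\Big)^{3/4}dz .
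\]
Since $h$ is unimodal, $\int_{\{h\le h(\tau)\}}|h'|h^{-3/4}\le8h(\tau)^{1/4}$. Outside an interval of length at most $2\eps$ we have $|h'|/h\ge\sqrt N$, that is, $\eps h\le|h'|/N$. On this interval the term $\eps h$ contributes at most $2\eps^2h(\tau)$. So the right-hand side is at most $CMh(\tau)/N$, and Fubini's theorem finishes the proof.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{1.} \emph{Reductions.}
If $\lambda_1\ge2N$, let $Y$ be a point. On both $X$ and $\Sigma Y$, every $1$-Lipschitz function is within $N^{-1/2}$ of a constant. Thus $\Do^2\le1/N\le2(1/N-1/\lambda_1)$.

Otherwise we use Section 3 with $\lambda=\lambda_1$. Let $m_Y=T(0,\cdot)_\#\q$, and let $Y$ be its support. It suffices to prove
\[
\Do(X,\Sigma Y)\le C\eta,\qquad\text{where }\eta=\sqrt{\delta/N}.
\]
Indeed, $Y$ does not depend on $\delta$, so we may let $\delta\downarrow\lambda_1/N-1$. Moreover $(\lambda_1-N)/N^2\le2(1/N-1/\lambda_1)$.

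Suppose $N<2$. Then $X$ is an interval or a circle \cite{KL}. A circle is impossible, since the density is locally strictly log-concave. So in the proof of Proposition \ref{meridians} we can take $X\subset\R$ as the only needle, with $T$ increasing and $T(0)=0$. From $|w_t|=|\nabla u|T'$ we get $(1-T')\cos t\le e_1$. Since $\nu_N([|t|,\pi/2])\le\frac\pi2h_N(t)\cos t$, it follows that
\begin{equation}\label{oned}
\int|t-T(t)|\,d\nu_N=\int_I(1-T'(t))\,\nu_N([|t|,\pi/2])\,dt\le\frac\pi2\|e_1\|_{L^1}\le C\eta .
\end{equation}
Lipschitz functions extend to $\R$, so this proves the claim. From now on $N\ge2$ and $\eps=N^{-1/2}$.

\smallskip
\textbf{2.} \emph{The rotation.}
We identify $I\times I$ with the upper hemisphere of $\mathbb S^2$ by
\[
\omega=(\sin a,\ \cos a\sin t,\ \cos a\cos t).
\]
Then $\nu_{N+1}\otimes\nu_N$ is proportional to $\omega_3^{N-1}$ times the area. So $P_0=\nu_{N+1}\otimes\nu_N\otimes\q$ is invariant under
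\[
R_\theta(\omega,q)=(\omega_1\cos\theta+\omega_2\sin\theta,\ \omega_2\cos\theta-\omega_1\sin\theta,\ \omega_3,\ q).
\]
The generator of this rotation is $\sin t\,\partial_a-\tan a\cos t\,\partial_t$.

The map $\Psi(a,t,q)=(a,T(t,q))$ sends $P_0$ to $m_Z$ and is $1$-Lipschitz in $\omega$. For $F\in\Lip_1(Z)$ let $\dot F$ be the derivative of $F\circ\Psi$ along the rotation. Since $F(a,\cdot)$ is $(\cos a)$-Lipschitz, \eqref{velocity} and \eqref{field} give
\begin{equation}\label{drift}
|\dot F-\langle\nabla F,b\rangle\circ\Psi|\le e:=e_0+|\sin a|\,e_1\qquad P_0\text{-a.e.}
\end{equation}

Put $\Phi_\theta=\Psi\circ R_\theta$ and $\Phi^*_\theta(a,t,q)=\Phi_\theta(0,t,q)$. Then
\[
\Phi^*_0=(0,T(t,q)),\qquad\Phi^*_{\pi/2}=(t,T(0,q)).
\]
Let $P$ be $P_0$ conditioned on the slab $\{|\sin a|\le\eta\}$. Under $P$, the pair $(t,q)$ still has law $\nu_N\otimes\q$. So $(\Phi_0^*,\Phi_{\pi/2}^*)$ defines a coupling of $X$ and $\Sigma Y$, both of which are isometrically embedded in $Z$. As $\eta\le\eps$, we have $h_{N+1}\ge\sqrt N/C$ on the slab. Therefore
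\begin{equation}\label{slab}
P\le MP_0\quad\text{with }M=C/\sqrt\delta,\qquad d(\Phi_\theta,\Phi_\theta^*)\le2\eta\quad P\text{-a.e.}
\end{equation}

Fix $\rho$ with $|\rho|\le1$ and $\int\rho\,dP=0$, and set
\[
W(\theta)=\max_{F\in\Lip_1(Z)}\int\rho\;F\circ\Phi_\theta\,dP .
\]
This function is Lipschitz in $\theta$. Lipschitz functions on $X$ and $\Sigma Y$ extend to $Z$ with the same constant. So by Lemma \ref{dual} and \eqref{slab} it remains to prove
\begin{equation}\label{goal}
\int_0^{\pi/2}|W'(\theta)|\,d\theta\le C\eta .
\end{equation}

\smallskip
\textbf{3.} \emph{Three integrals in $\theta$.}
Let $\mu_\theta=(\Phi_\theta)_\#P\le Mm_Z$, and define $\ell_\theta,\sigma,G_\theta$ on $Z$ by \eqref{defg}. We claim that
\begin{gather}
\int_0^{\pi/2}\!\!\int e\circ R_\theta\,dP\,d\theta\le C\eta,\qquad
\int_0^{\pi/2}\|\ell_\theta\|_{L^{4/3}(\mu_\theta)}\,d\theta\le C\eta,\label{int12}\\
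\frac MN\int_0^{\pi/2}\!\!\int G_\theta\,dm_Z\,d\theta\le C\eta .\label{int3}
\end{gather}

Put $\varrho=(\omega_1^2+\omega_2^2)^{1/2}\ge\max\{|\sin a|,|\sin t|\}$. A given point lies in the rotated slab for a set of angles of measure at most $C\eta/\varrho$. Since $M\eta=C\eps$, we get
\[
\bar P:=\int_0^{\pi/2}(R_\theta)_\#P\,d\theta\le\frac{C\eps}\varrho\,P_0 .
\]
Thus $\int|\sin a|e_1\,d\bar P\le C\eps\|e_1\|_{L^1}\le C\eta$. By \eqref{moments} and H\"older's inequality,
\[
\int e_0^{4/3}d\bar P\le C\int\Big(\frac\eps{|\sin a|}\Big)^{3/4}\Big(\frac\eps{|\sin t|}\Big)^{1/4}e_0^{4/3}\,dP_0\le C\|e_0\|_{L^2}^{4/3}\le C\eta^{4/3}.
\]
We have $s\circ\Psi=\omega_1$ and $|v\circ\Psi-\omega_2|\le e_0$. Hence $|\ell_\theta\circ\Phi_\theta|\le\eta+e_0\circ R_\theta$ on the slab. This proves \eqref{int12}.

As a function of $\theta$, $\ell_\theta$ is a sinusoid of amplitude at least $|s|=\eps\sigma$. So, for $B>0$,
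\[
\int_0^{\pi/2}\min\{1,(B/|\ell_\theta|)^{3/2}\}\,d\theta\le\frac{CB}{\eps\sigma}.
\]
Therefore $\int_0^{\pi/2}G_\theta\,d\theta\le C\eps(1+\sigma)\sigma^{-1/2}\HH^2$. Here $\sigma$ depends only on $a$, the function $H$ depends only on $x$, and $\cos^{-2}a\,d\nu_{N+1}=\frac N{N-1}d\nu_{N-1}$. By \eqref{moments} and Lemma \ref{hess}, the double integral in \eqref{int3} is at most $C\eps N\delta$. Since $M\eps\delta=C\eta$, this proves \eqref{int3}.

\smallskip
\textbf{4.} \emph{The derivative of $W$.}
Let $W$ be differentiable at $\theta$, and let $F$ be a maximizer for $W(\theta)$. The function $\theta'\mapsto\int\rho\,F\circ\Phi_{\theta'}\,dP$ is $C^1$, because $\dot F$ is bounded and rotations act continuously on $L^1(P_0)$. It touches $W$ from below at $\theta$. So $W'(\theta)=\int\rho\;\dot F\circ R_\theta\,dP$.

Write $(\Phi_\theta)_\#(\rho P)=\rho_\theta m_Z$. Then $|\rho_\theta|m_Z\le\mu_\theta\le Mm_Z$, and \eqref{drift} gives
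\begin{equation}\label{der}
|W'(\theta)|\le\Big|\int\langle\nabla F,b\rangle\rho_\theta\,dm_Z\Big|+\int e\circ R_\theta\,dP .
\end{equation}

We apply Theorem \ref{loc} on $Z$, with dimension $N+1$, to $F$ and $\rho_\theta$. By Lemmas \ref{second} and \ref{lift}, the hypotheses of Lemma \ref{path} hold on every compact segment of a.e. needle. Moreover $\langle\nabla F,b\rangle=J$ a.e. along it. On each needle, the positive and the negative part of $\rho_\theta h_q$ have the same mass. We couple them by their product divided by this mass, and integrate over the needles. The result is a measure $\Pi$ on segments, whose endpoints $z,z'$ are distributed according to $\rho_\theta^\pm m_Z\le\mu_\theta$. Lemmas \ref{path} and \ref{flux} yield
\begin{align*}
\Big|\int\langle\nabla F,b\rangle\rho_\theta\,dm_Z\Big|&\le\int|J(L)-J(0)|\,d\Pi\\
&\le\int NSLE\,d\Pi+\frac{CM}N\int G_\theta\,dm_Z .
\end{align*}

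To bound the first term on the right, note that $d(\Phi_\theta,\Phi_0^*)\le|a|+2|t|$. The map $\Phi_0^*$ has law $m$, and $s\circ\Phi_0^*=0$. By \eqref{conc} and \eqref{moments}, there is a constant $c_F$ with
\[
\|F-c_F\|_{L^8(\mu_\theta)}+\|s\|_{L^8(\mu_\theta)}\le C\eps .
\]
On our segments, $L=|F(z)-F(z')|$ and $S\le|s(z)|+L$. Therefore $\|NSL\|_{L^4(\Pi)}\le C$, and H\"older's inequality gives
\[
\int NSLE\,d\Pi\le C\|\ell_\theta\|_{L^{4/3}(\mu_\theta)} .
\]
We insert these bounds in \eqref{der} and integrate in $\theta$. By \eqref{int12} and \eqref{int3} we obtain \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{distortion}]
If $\lambda_1\ge2N$, use $\GW\le\pi$. If $N<2$, use \eqref{oned}. In the remaining case we keep the previous notation.

Let $\zeta,\zeta'$ be independent with law $P$, and put $z=\Phi_\theta(\zeta)$ and $z'=\Phi_\theta(\zeta')$. Almost surely there is a unique geodesic $\gamma:[0,L]\to Z$ from $z'$ to $z$. Moreover $z$ lies on a needle of $d(z',\cdot)$, and $z'$ lies on a needle of $d(z,\cdot)$. By Lemma \ref{second} for these two functions, Lemma \ref{path} applies to $\gamma$. We use \eqref{drift} in each variable. For a.e. $(\theta,\zeta,\zeta')$ this gives
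\[
\Big|\frac d{d\theta}d(z,z')\Big|\le|J(L)-J(0)|+e(R_\theta\zeta)+e(R_\theta\zeta').
\]

Fix $z'$ and a needle of $d(z',\cdot)$, parametrized by the distance from $z'$, with density $h$. For $L/2\le\tau\le L$,
\[
h(\tau)^{1/N}\ge\frac{\sin\tau}{\sin L}h(L)^{1/N}\ge\frac{\kappa(\tau)}2h(L)^{1/N}.
\]
Since $z$ has law $\mu_\theta\le Mm_Z$, we get $\E\int_{L/2}^L\kappa^NG_\theta\,d\tau\le2^N\pi M\int G_\theta\,dm_Z$. The other half of $\gamma$ is symmetric. Also $SL\le\pi$. Thus Lemma \ref{path}, \eqref{int12} and \eqref{int3} give
\[
\E\int_0^{\pi/2}\Big|\frac d{d\theta}d(z,z')\Big|\,d\theta\le C(N)\eta .
\]
By \eqref{slab}, the coupling $(\Phi_0^*,\Phi_{\pi/2}^*)$ has the required distortion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gauss}]
For large $N$, the manifold satisfies $RCD^*(K_N,N)$ with $K_N=K-\max|\nabla V|^2/(N-\dim M)$. Let $Y_N\subset M$ be given by Theorem \ref{main}. Along a subsequence, the measures $m_{Y_N}$ converge weakly to a measure $m_Y$ with support $Y$. The latitude measures converge in $W_1$ to the Gaussian measure.

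The suspension distance $d_N$ and the product distance $d_\infty$ differ by at most $\diam M$. As $N\to\infty$, their difference tends to zero uniformly for bounded latitudes. So $|d_N-d_\infty|(z,z')\le E_N(z)+E_N(z')$, where the functions $E_N\ge0$ have means tending to zero. If $f$ is $1$-Lipschitz for $d_N$, then
\[
z\mapsto\inf_{z'}\{f(z')+E_N(z')+d_\infty(z,z')\}
\]
is $1$-Lipschitz for $d_\infty$ and differs from $f$ by at most $E_N$. The same holds with the two distances exchanged. Finally, two measures on the same metric space have $\Do$-distance at most $W_1$. Hence $\Do(\Sigma_{K_N,N}Y_N,\R\times Y)\to0$, and the corollary follows.
\end{proof}

\section{Optimality of the exponent}

\begin{proof}[Proof of Theorem \ref{sharp}]
In this proof $N>2$ is fixed, and constants may depend on it.

\smallskip
\textbf{1.} Let $\Lambda=\{x\in\mathbb S^2:x_2,x_3\ge0\}$. For small $r\in\R$, let $m_r$ be the probability measure on $\Lambda$ with density proportional to $(x_2+x_3+rx_1)_+^{N-2}$. Its support $X_r$ is convex. The density is the $(N-2)$-th power of a linear function, so the $N$-Bakry--\'Emery tensor equals $(N-1)g$. Thus $X_r$ satisfies $RCD^*(N-1,N)$. In total variation,
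\begin{equation}\label{expand}
m_r=m_0+r\dot m+O(r^2),\qquad\dot m=\frac{(N-2)x_1}{x_2+x_3}\,m_0 .
\end{equation}
Indeed, the region $\{x_2+x_3\le2|r|\}$ contributes $O(|r|^N)$. Elsewhere the Taylor remainder is $O(r^2(x_2+x_3)^{N-4})$, which is integrable because $N>2$.

It follows that $\int x_1dm_r=O(r)$ and $\int x_1^2dm_r=\frac1{N+1}+O(r^2)$. As $|\nabla x_1|^2=1-x_1^2$, testing with $x_1$ gives $\lambda_1(X_r)\le N+O(r^2)$.

\smallskip
\textbf{2.} Suppose that, along a sequence $r\downarrow0$, there are suspensions $W_r$ with $\Do(X_r,W_r)=o(r)$ or with $\GW(X_r,W_r)=o(r)$. Let $w$ be a random point of $W_r$, and let $w'$ be its reflection under $a\mapsto-a$. Using an almost optimal coupling, choose $x$ coupled to $w$ and $x'$ coupled to $w'$. Let $(y,y')$ be an independent copy of $(x,x')$. We claim that
\begin{equation}\label{gram}
\E|d(x,y)-d(x',y')|=o(r).
\end{equation}

For $\GW$ this is the triangle inequality. For $\Do$, consider the $1$-Lipschitz functions $f_n=\arcsin\langle\cdot,n\rangle$, $n\in\mathbb S^2$. There are $g_n\in\Lip_1(X_r)$ with $\E|f_n(x')-g_n(x)|=o(r)$, uniformly in $n$. We can take them piecewise constant in $n$. Now choose $n=(x'-y')/|x'-y'|$, so that $f_n(x')-f_n(y')=d(x',y')$. Then
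\[
d(x',y')-d(x,y)\le|f_n(x')-g_n(x)|+|f_n(y')-g_n(y)| .
\]
In polar coordinates about $x'$, the map $y'\mapsto n$ sends the radius $L$ to $(\pi-L)/2$, and its Jacobian is at least $1/4$. So the law of $n$ given $(x,x')$ has bounded density, and so does its law given $(y,y')$. Hence the right-hand side has mean $o(r)$. The left-hand side has mean zero, and \eqref{gram} follows.

\smallskip
\textbf{3.} By \eqref{gram}, $\E|\langle x,y\rangle-\langle x',y'\rangle|=o(r)$. Multiply the difference by $y'$ and average over $(y,y')$. The second moment matrix of $m_r$ is uniformly invertible, so we find bounded matrices $A_r$ with $\E|x'-A_rx|=o(r)$. Substituting back gives $\E|\langle(A_r^TA_r-\mathrm{Id})x,y\rangle|=o(r)$. So, after a change of order $o(r)$, the matrix $A_r$ is orthogonal.

Along a subsequence, $A_r\to A_0$, and $A_0$ preserves $m_0$ and $\Lambda$. We show that it exchanges the two vertices of $\Lambda$. Fix $\beta>0$, and condition on the event that $w$ and its independent copy are within $\beta$ of the north pole. The probability of this event is positive and independent of $r$.
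\begin{itemize}
\item For $\Do$, approximating the latitude by a function in $\Lip_1(X_r)$ gives $d(y,y')\ge\pi-2\beta-o(1)$ in probability.
\item For $\GW$, we have $d(x,y)\le2\beta+o(1)$ and $d(x,y')\ge\pi-2\beta-o(1)$ in probability.
\end{itemize}
In both cases $A_0$ moves a point of $\Lambda$ by at least $\pi-4\beta$. The vertices are the only antipodal pair in $\Lambda$, so they are exchanged. Hence $A_0$ reverses $x_1$ and preserves $x_2+x_3$. In particular $(A_0)_\#m_r=m_{-r}$.

\smallskip
\textbf{4.} Write $A_r=\exp(\tau_r\xi_r)A_0$, where $0\le\tau_r\to0$ and the $\xi_r$ are rotation fields of norm one. We may assume $\xi_r\to\xi$. For smooth $\phi$, \eqref{expand} gives
\[
o(r)=\int(\phi\circ A_r-\phi)\,dm_r=\tau_r\int\xi\phi\,dm_0-2r\int\phi\,d\dot m+o(\tau_r+r).
\]
Dividing by $\tau_r+r$ and passing to a subsequence, we find $\alpha\in[0,1]$ such that
\[
\alpha\int\xi\phi\,dm_0=2(1-\alpha)\int\phi\,d\dot m\qquad\text{for all smooth }\phi .
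\]
A non-zero rotation field cannot be tangent to both sides of $\Lambda$, and the density of $m_0$ is positive on the open sides. So, after integration by parts, the left-hand side contains a non-zero boundary measure unless $\alpha=0$. As $\dot m$ is absolutely continuous, $\alpha=0$. But then $\dot m=0$, a contradiction.
\end{proof}

\section{Final remarks}\label{final}

We first explain why the usual stronger distances cannot replace $\Do$ in Theorem \ref{main}. Let $K=1$, and let $X$ be the $n$-sphere of radius $\sqrt{n-1}$. It satisfies $RCD^*(1,N)$ for all $N\ge n$, with deficit at most $1/n$. Take $N$ very large compared with $n$. Every suspension has diameter $\pi\sqrt{N-1}$, so it is far from $X$ in the Gromov--Hausdorff sense.

It is also far from $X$ in Gromov's box distance, which is equivalent to the Gromov--Prokhorov distance. Suppose that a coupling preserves distances up to $1/10$ on a set of measure $9/10$. Take random points $z,z'$ on one meridian, with independent latitudes. Let $x,x'$ be coupled to them, and let $z''$ be coupled to $-x$. With positive probability, all three pairs lie in the good set, all three latitudes lie in $[-10,10]$, and $d(z,z')\ge1$. On the sphere, $d(x,-x)-d(x',-x)=d(x,x')$. Hence $d(z,z'')-d(z',z'')\ge7/10$. But for large $N$ these two distances are arbitrarily close to product distances of size about $\pi\sqrt n$. So they differ by $O(n^{-1/2})$, a contradiction for large $n$.

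Three questions are not settled here. We do not show that the cross-section $Y$ can be chosen to satisfy a curvature-dimension condition, as it does in the equality case \cite{KeO}. We do not determine the best exponent for fixed $N\le2$. Finally, Corollary \ref{gauss} is not proved for general $RCD(K,\infty)$ spaces, since we use Theorem \ref{loc} and Lemma \ref{second} only in finite dimension.

\end{document}
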